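\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{dsfont}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Lemma}[Defn]{Lemma}
\newtheorem{prop}[Defn]{Proposition}
\newtheorem{Corollary}[Defn]{Corollary}
\newtheorem{main}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[Defn]{Remark}
\newtheorem{Example}[Defn]{Example}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathds{k}}
\newcommand{\NN}{\mathds{N}}
\newcommand{\Fq}{\mathds{F}_q}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fj}{\mathfrak{i}}
\newcommand{\fn}{\mathfrak{n}}
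\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Aug}{\mathfrak{I}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}

\title[Polynomiality ideals of congruences]{Polynomiality ideals of congruences, with applications to the strong artinian conjecture and to functors on free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\kk$ be a field and $\cC$ a Lawvere theory.
We attach a polynomiality ideal to each finite family of congruences of a free algebra.
If $\cC$ is locally finite, these ideals stratify the whole category of functors from $\cC$ to $\kk$-vector spaces, with one locally finite stratum for each finite algebra.
For vector spaces over a finite field of the same characteristic as $\kk$, this proves the strong artinian conjecture in the sharp form proposed by Djament: the layers of the Krull filtration are the categories of locally finite Grassmannian functors, and $V\mapsto\kk[V^n]$ has Krull dimension $n$.
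We obtain the corresponding statement for finite rings and for relatively free finite $p$-groups.
For any variety of groups, the stratification contains every functor with finite-dimensional values.
We deduce that the finitely generated ones are noetherian, and of finite length in characteristic zero, and we parametrize the simple ones.
For a finite group $G$, the Krull dimension of $\kk[\Hom(-,G)]$ in characteristic $p$ is the $p$-adic valuation of $|G|$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivating questions}

Throughout, $\kk$ is a field and $\cC$ is a Lawvere theory.
Thus the objects of $\cC$ are the integers $m\geq0$, and $\cC(r,m)=\cC_r^{\,m}$, where $\cC_r$ is the free algebra of rank $r$.
The theory is \emph{locally finite} if every $\cC_r$ is finite.
Functors from $\cC$ to $\kk$-vector spaces are called \emph{$\cC$-modules}.
Every algebra $A$ gives a $\cC$-module
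$$P_A(m)=\kk[A^m],$$
and the modules $P_{\cC_r}$ are projective generators.

When $\cC$ has a zero object, Kim \cite{Kim} describes the polynomial modules by a filtration of two-sided ideals, the polynomiality ideals.
Under a mild hypothesis he identifies them with powers of augmentation ideals.
His main examples are the theories $\mathbf{F}^{\mathsf o}$, $\mathbf{N}_c^{\mathsf o}$ and $\mathbf{N}_{c,p}^{\mathsf o}$ of all groups, of nilpotent groups of class at most $c$, and of groups whose $(c+1)$-st dimension subgroup over $\mathds{F}_p$ is trivial.
Even for finite $A$, however, the module $P_A$ is usually far from polynomial.
This raises two questions.
\begin{enumerate}
\item[(Q1)] How is a finitely generated $\cC$-module with finite-dimensional values assembled from polynomial data?
\item[(Q2)] What is its Krull dimension, and what are the layers $\cK_n/\cK_{n-1}$ of the Krull filtration?
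\end{enumerate}

For additive categories, (Q1) is the subject of the Steinberg decompositions of Djament, Touz\'e and Vespa \cite{DTV}.

Question (Q2) is a long-standing problem when $\cC$ is the category of finite-dimensional vector spaces over $\Fq$ and $\kk=\Fq$.
Write $P(V)=\kk[V]$.
The artinian conjecture of Lannes and Schwartz says that every $P^{\otimes n}$ is noetherian.
It was proved by Putman and Sam \cite{PS} and by Sam and Snowden \cite{SS}.
Its strong form, usually stated for the dual functors, says that $P^{\otimes n}$ has Krull dimension $n$; see \cite{Kuhn94,Pow98b,Pow00}.
Djament \cite{Dja07} refined it to a conjectural description of every layer $\cK_n/\cK_{n-1}$, which he called the extremely strong artinian conjecture.
Over $\mathds{F}_2$, the structure of $P^{\otimes 2}$ was determined by Powell \cite{Pow98a} and that of $P^{\otimes 3}$ by Djament \cite{Dja09}.
The proofs of noetherianity do not determine the Krull filtration (see \cite{Dja16}), and we know of no proof of either stronger conjecture for general $n$.
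When the characteristic of $\kk$ does not divide $q$, finitely generated modules have finite length by a theorem of Kuhn \cite{Kuhn15}, extended to finite rings by Djament and Gaujal \cite{DG}.

\subsection{Main results}

For a congruence $\alpha$ of an algebra $A$, let $\fp_\alpha$ be the kernel of $P_A\to P_{A/\alpha}$.
We view $P_A$ as the tensor algebra on $\kk[A]$, with its symmetric group actions, and we multiply the ideals $\fp_\alpha$ in this algebra (Section \ref{sec:ideals}).
An element $x\in F(r)$ of a $\cC$-module defines a map $\ev_x:P_{\cC_r}\to F$.
An ideal \emph{kills} $x$ if it lies in the kernel of $\ev_x$.

Call a class $\cS$ of finite algebras \emph{closed} if it is stable under isomorphisms, subalgebras and quotients.
Let $\cA_\cS$ be the category of $\cC$-modules $F$ in which each $x\in F(r)$ is killed by some product
$$\fp_{\alpha_1}\cdots\fp_{\alpha_s},\qquad \cC_r/\alpha_i\in\cS .$$
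If $\cC$ has a zero object and $\cS$ consists of the one-element algebras, these are the analytic modules.
A finitely generated module lying in some $\cA_\cS$ is called \emph{virtually polynomial}.
For a locally finite theory, every finitely generated module is virtually polynomial.

For a finite algebra $B$, let $\cE_B$ be the category of pairs $(m,\alpha)$, where $\alpha$ is a congruence of $\cC_m$ with $\cC_m/\alpha\cong B$.
A functor $M$ from $\cE_B$ to vector spaces gives a $\cC$-module
$$\omega_B(M)(m)=\bigoplus_\alpha M(m,\alpha).$$
Let $\cA(B)$ be the category of those $M$ for which each element of $M(m,\alpha)$ is killed by a power of $\fp_\alpha$.
Section \ref{sec:relative} gives the details.

The next two theorems assume a finiteness condition (F), stated in Section \ref{sec:F}.
It holds for all locally finite theories and for the theory of every variety of groups.

\begin{main}[see Section \ref{sec:proof1}] \label{thm:layers}
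Let $\cS'\subset\cS$ be closed classes such that $\cS'$ contains every proper subquotient of every member of $\cS$.
Then $\cA_{\cS'}$ and $\cA_\cS$ are localizing subcategories, and the functors $\omega_B$ induce an equivalence
$$\prod_{B}\cA(B)\ \xrightarrow{\ \simeq\ }\ \cA_\cS/\cA_{\cS'},$$
where $B$ runs over the isomorphism classes in $\cS\smallsetminus\cS'$.
Every finitely generated object of $\cA(B)$ has finite length.
\end{main}

\begin{main}[see Section \ref{sec:proof2}] \label{thm:finite}
Let $F$ be a virtually polynomial $\cC$-module.
\begin{enumerate}
\item $F$ is noetherian and has finite Krull dimension.
\item There are finitely many finite algebras $C$ and polynomials $\varphi_C\in\mathds{Q}[t]$ such that $\dim F(m)=\sum_C\varphi_C(m)\,|C|^m$ for all $m\geq1$.
\end{enumerate}
The Grothendieck group of virtually polynomial modules is free abelian on the classes $[\omega_B(S)]$, where $B$ is a finite algebra and $S$ is a simple object of $\cA(B)$, both taken up to isomorphism.
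\end{main}

For locally finite theories, noetherianity is already a consequence of \cite{SS}; our proof does not assume it.

\subsection{The Krull filtration, and functors on groups}

The first application answers (Q2) for vector spaces.
Following \cite{Dja07}, let $\mathcal{F}_{\mathrm{Gr},n}$ be the category of $\kk$-vector space valued functors on pairs $(V,W)$, where $W$ is an $n$-dimensional subspace of a finite-dimensional $\Fq$-vector space $V$.
The morphisms $(V,W)\to(V',W')$ are the linear maps carrying $W$ onto $W'$.
Put $\omega_n(M)(V)=\bigoplus_W M(V,W)$.

\begin{main}[the extremely strong artinian conjecture] \label{thm:artinian}
Let $\cC$ be the category of finite-dimensional $\Fq$-vector spaces, and let $\kk$ have the same characteristic as $\Fq$.
For every $n\geq0$, the functor $\omega_n$ induces an equivalence
$$\mathcal{F}^{\mathrm{lf}}_{\mathrm{Gr},n}\ \xrightarrow{\ \simeq\ }\ \cK_n/\cK_{n-1}$$
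from the category of locally finite objects of $\mathcal{F}_{\mathrm{Gr},n}$.
Moreover:
\begin{enumerate}
\item $P^{\otimes n}$ has Krull dimension $n$.
\item If $S\in\mathcal{F}_{\mathrm{Gr},n}$ is simple, then $\omega_n(S)$ has Krull dimension $n$, and all its proper quotients have smaller Krull dimension.
\item If $F\neq0$ is finitely generated of Krull dimension $n$, then there are polynomials $\varphi_i$, with $\varphi_n\neq0$, such that $\dim F(\Fq^m)=\sum_{i=0}^n\varphi_i(m)q^{im}$ for all $m\geq1$.
\end{enumerate}
\end{main}

The proof applies to other theories, including $\mathbf{N}_{c,p}^{\mathsf o}$.
The \emph{height} $\hgt(B)$ of a finite algebra is the maximal number of steps in a chain of successive proper subquotients starting at $B$.
Let $\cH_n$ be the closed class of algebras of height at most $n$.

\begin{main} \label{thm:krull}
Assume one of the following:
\begin{enumerate}
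\item[(a)] $\operatorname{char}\kk=p$ and $\cC$ is the theory of modules over a finite ring of $p$-power order;
\item[(b)] $\operatorname{char}\kk=p$ and $\cC$ is the theory of a locally finite variety of $p$-groups;
\item[(c)] $\kk$ is arbitrary and $\cC$ is the theory of pointed sets.
\end{enumerate}
Then $\cA(B)$ is the category of all locally finite functors on $\cE_B$, and
$$\cK_n=\cA_{\cH_n},\qquad \cK_n/\cK_{n-1}\simeq\prod_{\hgt(B)=n}\cA(B).$$
For a finite algebra $A$, the Krull dimension of $P_A$ is $\hgt(A)$.
This is the length of $A$ in case (a), $\log_p|A|$ in case (b), and $|A|-1$ in case (c).
\end{main}

Both theorems are proved in Section \ref{sec:artinian}.
The last application answers (Q1) for every variety of groups, in particular for $\mathbf{F}^{\mathsf o}$ and $\mathbf{N}_c^{\mathsf o}$.
Here $v_p$ is the $p$-adic valuation and $O_p(B)$ is the largest normal $p$-subgroup of $B$.
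We set $v_0=0$ and $O_0(B)=1$.

\begin{main}[see Section \ref{sec:groups}] \label{thm:groups}
Let $\cC$ be the theory of a variety of groups, and let $p=\operatorname{char}\kk\geq0$.
\begin{enumerate}
\item A finitely generated $\cC$-module has finite-dimensional values if and only if it is virtually polynomial.
If $p=0$, such a module has finite length.
\item For every finite group $G$ in the variety, $P_G$ has Krull dimension $v_p(|G|)$.
\item The simple $\cC$-modules with finite-dimensional values are the socles of the modules $\omega_B(S)$, where $B$ is a finite group in the variety with $O_p(B)=1$ and $S\in\cA(B)$ is simple.
The pair $(B,S)$ is unique up to isomorphism.
\end{enumerate}
\end{main}

\subsection{The method and further questions}

The identity $\fp_\alpha+\fp_\gamma=\fp_{\alpha\vee\gamma}$ makes distinct congruences comaximal up to smaller algebras, so that one can imitate the Chinese remainder theorem.
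The difficulty lies in the error terms.
They are small as modules over a tensor algebra, and we need them to be small as functors.
An Artin--Rees lemma provides this passage (Proposition \ref{prop:key}).

Several ingredients have precedents.
Describing polynomiality by ideals is the point of view of \cite{Kim}.
The functors $\omega_B$ extend Djament's $\omega_n$, and Lemma \ref{lem:sub} is modelled on the simplicity theorems of \cite{Pow98b,Dja07}, which work modulo a differently defined subcategory.
Isolating one term of a linear relation by difference operators is a classical device for functional equations; products of such operators along several subgroups are studied by Austin \cite{Austin}.
The tensor algebra with its symmetric group actions is a twisted commutative algebra, and our use of Higman's lemma follows the Gr\"obner method of \cite{SS}.

We do not determine the Krull dimension of each $\omega_B(S)$ for an arbitrary locally finite theory.
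Nor do we treat finitely generated modules with infinite-dimensional values, such as the projective generators of positive rank over $\mathbf{N}_c^{\mathsf o}$.

\vspace{2mm}
Section \ref{sec:ideals} introduces the ideals and proves the Artin--Rees lemma.
Section \ref{sec:analytic} studies the categories $\cA_\cS$, and Section \ref{sec:strat} proves Theorems \ref{thm:layers} and \ref{thm:finite}.
Section \ref{sec:bounds} gives lower and upper bounds for Krull dimensions.
Sections \ref{sec:artinian} and \ref{sec:groups} contain the applications.

\section*{Notation}

\begin{itemize}
\item $t_1,\dots,t_r$ are the free generators of $\cC_r$, and $\id_r=(t_1,\dots,t_r)\in\cC(r,r)$.
\item A \emph{subquotient} of a finite algebra $B$ is a quotient of a subalgebra. It is \emph{proper} if it has fewer elements than $B$.
\item $[\leq B]$ and $[<B]$ are the closed classes of subquotients and of proper subquotients of $B$.
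\item A congruence is \emph{minimal} if it is minimal among the congruences other than equality.
\end{itemize}

\section{Polynomiality ideals of congruences} \label{sec:ideals}

In this section, we construct the ideals and establish the commutative algebra needed later.

\subsection{Recollections}

An \emph{algebra} is a product-preserving functor $m\mapsto A^m$ from $\cC$ to sets.
We identify a tuple $a\in A^r$ with the homomorphism $\cC_r\to A$ sending $t_i$ to $a_i$.
In particular, $f\in\cC(r,m)$ is a homomorphism $\cC_m\to\cC_r$.
For a congruence $\alpha$ of $\cC_r$, let $f_*\alpha$ be its inverse image under this homomorphism.
Then $\cC_m/f_*\alpha$ embeds in $\cC_r/\alpha$.
The join $\alpha\vee\gamma$ of two congruences is their join as equivalence relations.

We use localizing subcategories and quotient categories as in \cite{Gabriel}.
The \emph{Krull filtration} of a Grothendieck category starts with $\cK_{-1}=0$, and $\cK_n$ is the localizing subcategory generated by the objects having finite length modulo $\cK_{n-1}$.
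The Krull dimension $\Kdim X$ is the least $n$ with $X\in\cK_n$.
We need two standard facts.
\begin{enumerate}
\item[(K1)] If every proper quotient of $X$ lies in $\cK_{n-1}$, then $X\in\cK_n$.
\item[(K2)] If $X\in\cK_n$ is noetherian, then $X$ has finite length modulo $\cK_{n-1}$. Hence, in any descending chain of subobjects of $X$, almost all successive quotients lie in $\cK_{n-1}$.
\end{enumerate}

\subsection{An Artin--Rees lemma}

Let $T(V)=\bigoplus_m V^{\otimes m}$ be a tensor algebra.
By an \emph{ideal} of $T(V)$ we always mean a graded two-sided ideal $\fa=\bigoplus_m\fa(m)$ which is stable under permutations of the tensor factors.
The product $\fa\fb$ is the ideal generated by the $y\otimes z$ with $y\in\fa$ and $z\in\fb$.
This product is associative and commutative, distributes over sums, and satisfies $\fa\fb\subset\fa\cap\fb$.
The empty product is $T(V)$.

\begin{Lemma}
For ideals $\fp,\fa_1,\dots,\fa_s$ and $e\geq1$, we have
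\begin{align}
\Big(\prod_i(\fp+\fa_i)\Big)^e&\subset\fp^e+\prod_i\fa_i, \label{eq:incl1}\\
\prod_{i<j}(\fa_i+\fa_j)^{2e}&\subset\sum_i\prod_{j\neq i}\fa_j^e\qquad(s\geq1). \label{eq:incl2}
\end{align}
\end{Lemma}
\begin{proof}
For the first inclusion, raise $\prod_i(\fp+\fa_i)\subset\fp+\prod_i\fa_i$ to the power $e$.
For the second, use $(\fa_i+\fa_j)^{2e}\subset\fa_i^e+\fa_j^e$ and expand the product.
Each term chooses one index from every pair, so at most one index is never chosen.
\end{proof}

\begin{Lemma} \label{lem:AR}
Let $V$ be finite-dimensional and let $J$ be an ideal of $T(V)$.
Then $J$ is finitely generated.
If $\fc$ is a finite product of ideals generated in degree one, then $\fc^N\cap J\subset\fc J$ for some $N$.
\end{Lemma}
\begin{proof}
First let $\fa$ be an ideal generated in degree one.
Choose a basis $E$ of $V$ containing a basis $E'$ of $\fa(1)$.
The words in $E$ form a basis of $T(V)$.
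Define the weight of a word as the number of its letters in $E'$, so that $\fa^N$ is spanned by the words of weight at least $N$.
Order the words of each length first by weight and then lexicographically.
For a nonzero homogeneous $y$, let $\mathrm{in}(y)$ be the \emph{smallest} word occurring in $y$.
Inserting a fixed letter at a fixed position preserves this order and preserves $J$.

By Higman's lemma \cite{Higman}, any set of words in a finite alphabet has finitely many minimal elements for the subsequence order.
So there are $y_1,\dots,y_l\in J$ such that, for each nonzero homogeneous $y\in J$, the word $\mathrm{in}(y)$ arises from some $\mathrm{in}(y_i)$ by inserting letters.
The same insertions turn $y_i$ into an element $y'\in J$ with $\mathrm{in}(y')=\mathrm{in}(y)$.
Subtracting a multiple of $y'$ from $y$ gives zero or increases the initial word.
This process terminates, since there are finitely many words of each length.
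Thus the $y_i$ generate $J$.

Let $N$ exceed the weights of all $\mathrm{in}(y_i)$, and start the process with $y\in\fa^N\cap J$.
Every initial word that appears has weight at least $N$.
At each step, therefore, one of the inserted letters lies in $E'$, and $y'\in\fa J$.
This proves $\fa^N\cap J\subset\fa J$.

For $\fc=\fa_1\cdots\fa_s$, choose $N$ such that $\fa_i^N\cap(\fa_1\cdots\fa_{i-1}J)\subset\fa_1\cdots\fa_iJ$ for all $i$.
As $\fc^N\subset\fa_i^N$ for all $i$, these inclusions give $\fc^N\cap J\subset\fc J$.
\end{proof}

\subsection{The polynomiality ideals}

For an algebra $A$, we identify $\bigoplus_mP_A(m)$ with $T(\kk[A])$.
If $\fa$ is an ideal, let $\gen{\fa}$ be the $\cC$-submodule of $P_A$ that it generates.
The formula $(fy)\otimes z=(f\times\id)(y\otimes z)$ shows that $\gen\fa$ is an ideal and that
\begin{equation} \label{eq:gen}
\gen{\fa}\,\fb\subset\gen{\fa\fb}.
\end{equation}
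An ideal which is also a submodule will be called a \emph{$\cC$-ideal}.

For a congruence $\alpha$ of $A$, the kernel $\fp_\alpha$ of $P_A\to P_{A/\alpha}$ is a $\cC$-ideal.
It is generated as an ideal by the degree one elements $a-a'$ with $(a,a')\in\alpha$.
Consequently
$$\fp_\alpha+\fp_\gamma=\fp_{\alpha\vee\gamma}.$$
We also note that $\fp_\alpha^e(m)$ is spanned by elements supported on single fibres of $A^m\to(A/\alpha)^m$.
Finally,
\begin{equation} \label{eq:prime}
\text{if $\gamma_i\not\subset\alpha$ for all $i$, then }\ \fp_{\gamma_1}\cdots\fp_{\gamma_s}\not\subset\fp_\alpha ,
\end{equation}
because a tensor product of nonzero vectors of $\kk[A/\alpha]$ is nonzero.

\begin{Defn}
The \emph{polynomiality ideal} of a family of congruences $\alpha_1,\dots,\alpha_s$ of $A$ is the $\cC$-ideal $\gen{\fp_{\alpha_1}\cdots\fp_{\alpha_s}}$.
\end{Defn}

\begin{remark}
Suppose that $\cC$ has a zero object, and let $\top$ be the total congruence of $\cC_r$.
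Then $\gen{\fp_\top^{d+1}}$ is Kim's ideal $\mathtt{I}^{(d)}_\cC(-,r)$.
Indeed, by \cite[Section 5.3]{Kim} the latter is the submodule generated by $(\id_r-e_r)^{\otimes(d+1)}\in\fp_\top^{d+1}$, where $e_r$ is the zero endomorphism.
Conversely, $\fp_\top^{d+1}$ is spanned by images of the elements $(\id_r-e_r)^{\otimes j}$ with $j>d$, and Kim's ideals decrease with $d$.
\end{remark}

The next lemma is a relative form of \cite[Theorem 4]{Kim}.
For groups and modules we identify congruences with normal subgroups and submodules.

\begin{Lemma} \label{lem:aug}
Let $\cC$ be the theory of a variety of groups or of the modules over a ring.
Let $K$ be a congruence of an algebra $A$, and let $\Aug_m$ be the kernel of the map of group algebras $\kk[A^m]\to\kk[(A/K)^m]$.
Then $\gen{\fp_K^e}(m)=\Aug_m^e$, where the power on the right is taken in the group algebra.
\end{Lemma}
\begin{proof}
We have
$$\Aug_m^e=\sum_{e_1+\dots+e_m=e}\Aug_1^{e_1}\otimes\dots\otimes\Aug_1^{e_m}.$$
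This space contains $\fp_K^e(m)$.
It is contained in $\gen{\fp_K^e}(m)$, since each summand is obtained from $\fp_K^e$ by multiplying coordinates together.
It remains to see that the spaces $\Aug_m^e$ form a submodule.
By the displayed formula, they are preserved by inverting one coordinate and by multiplying two adjacent coordinates.
Permuting, repeating or deleting coordinates, inserting the unit, and applying a scalar to a coordinate are group homomorphisms $A^m\to A^{m'}$ sending $K^m$ into $K^{m'}$, so they preserve these spaces too.
Every morphism of $\cC$ is a composite of such operations.
\end{proof}

\subsection{A finiteness condition} \label{sec:F}

From now on, we assume that $\cC$ satisfies the following.
\begin{itemize}
\item[\textbf{(F)}] Every congruence $\alpha$ of finite index of $\cC_r$ is finitely generated, and $\gen{\fp_\alpha^e}(1)$ has finite codimension in $\kk[\cC_r]$ for all $e$.
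\end{itemize}
This is clear for a locally finite theory.
For a variety of groups, a normal subgroup $K$ of finite index in $\cC_r$ is a finitely generated group.
The quotients of $\kk[K]$ by the powers of its augmentation ideal are therefore finite-dimensional, and (F) follows from Lemma \ref{lem:aug}.

\begin{Lemma} \label{lem:F}
Let $\fa=\fp_{\alpha_1}\cdots\fp_{\alpha_s}$, where the $\alpha_i$ are congruences of finite index of $\cC_r$.
Then $\gen\fa(1)$ has finite codimension, and $P_{\cC_r}/\gen\fa$ has finite-dimensional values.
Moreover $\gen\fa=\gen\fq$ for an ideal $\fq\subset\fa$ generated by finitely many elements of degree $s$.
\end{Lemma}
\begin{proof}
The ideal $\fa$ contains $\fp_\gamma^s$, where $\gamma=\bigcap_i\alpha_i$.
So $V=\kk[\cC_r]/\gen\fa(1)$ is finite-dimensional, and $P_{\cC_r}/\gen\fa$ is a quotient of $T(V)$.

Let $\fq_i$ be the ideal generated by the $a-a'$, for $(a,a')$ in a finite generating set of $\alpha_i$.
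For any $\cC$-ideal $J$, the pairs $(a,a')$ with $a-a'\in J(1)$ form a congruence.
Hence $\gen{\fq_i}=\fp_{\alpha_i}$.
By \eqref{eq:gen}, we may take $\fq=\fq_1\cdots\fq_s$.
\end{proof}

\section{Modules supported on a class of algebras} \label{sec:analytic}

In this section, we show that $\cA_\cS$ is localizing, and we prove the criterion for membership in $\cA_\cS$ on which the paper rests.

\subsection{The categories $\cA_\cS$}

Fix a closed class $\cS$.
An \emph{$\cS$-ideal} of $P_A$ is a finite product $\fc=\prod_i\fp_{\gamma_i}$, possibly empty, with $A/\gamma_i\in\cS$.
For a homomorphism $h:A'\to A$, the product $\prod_i\fp_{h^{-1}\gamma_i}$ is an $\cS$-ideal of $P_{A'}$ which $h$ maps into $\fc$.
We call it a \emph{pullback} of $\fc$.

Recall that $\ev_x(d)=F(d)(x)$ for $x\in F(r)$ and $d\in\cC(r,m)$.
The following rules are immediate.
\begin{enumerate}
\item[(R1)] If $\fa$ and $\fb$ kill $x$, then so do $\fa+\fb$ and $\gen\fa$.
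\item[(R2)] If $\fa$ kills $x$ and $\fb$ kills $x'$, then $\fa\fb$ kills every linear combination of $x$ and $x'$.
\item[(R3)] If $\prod_i\fp_{\alpha_i}$ kills $x$ and $f\in\cC(r,m)$, then $\prod_i\fp_{f_*\alpha_i}$ kills $fx$.
\end{enumerate}
Thus a module belongs to $\cA_\cS$ as soon as each element of a generating set is killed by an $\cS$-ideal.
We have $\cA_\emptyset=0$.
By Lemma \ref{lem:F}, virtually polynomial modules have finite-dimensional values.

\begin{Example} \label{ex:PA}
Let $A$ be a finite algebra.
The module $P_A$ is generated by a tuple listing the elements of $A$.
A tuple $a$ is killed by $\fp_{\ker a}$, so $P_A\in\cA_{[\leq A]}$.
\end{Example}

\begin{prop} \label{prop:loc}
The subcategory $\cA_\cS$ is localizing.
\end{prop}
\begin{proof}
Stability under submodules, quotients and direct sums is clear.
Suppose that $F'$ and $F/F'$ lie in $\cA_\cS$, and let $x\in F(r)$.
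Choose an $\cS$-ideal $\fa=\fp_{\alpha_1}\cdots\fp_{\alpha_s}$ with $\ev_x(\fa)\subset F'$.
Let $\fq\subset\fa$ be as in Lemma \ref{lem:F}, with generators $y_1,\dots,y_l$ of degree $s$.
The elements
$$x_i=\ev_x(y_i\otimes\id_r)\in F'(s+r)$$
are all killed by one $\cS$-ideal $\fc$ of $P_{\cC_{s+r}}$.
Let $\fb$ be a pullback of $\fc$ along the homomorphism $\iota:\cC_r\to\cC_{s+r}$, $t_j\mapsto t_{s+j}$.
For $z\in\fb$ we have
$$\ev_x(y_i\otimes z)=\ev_{x_i}\big(t_1\otimes\dots\otimes t_s\otimes\iota(z)\big)=0 .$$
The permutations of the elements $y_i\otimes z$ span $\fq\fb$, so $\fq\fb$ kills $x$.
By (R1) and \eqref{eq:gen}, the $\cS$-ideal $\fa\fb\subset\gen{\fq\fb}$ kills $x$.
\end{proof}

\subsection{From ideals to functors}

\begin{prop} \label{prop:key}
Let $J'\subset J$ be $\cC$-ideals of $P_A$ such that $J'(1)$ has finite codimension in $\kk[A]$.
If $\fc J\subset J'$ for some $\cS$-ideal $\fc$, then $J/J'$ is a finitely generated object of $\cA_\cS$.
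\end{prop}
\begin{proof}
Put $V=\kk[A]/J'(1)$.
The kernel of $P_A\to T(V)$ is contained in $J'$.
Apply Lemma \ref{lem:AR} to the images of $J$ and $\fc$ in $T(V)$.
We obtain elements $y_1,\dots,y_l$ generating the ideal $J$ modulo $J'$, and an integer $N$ such that
$$\fc^N\cap J\subset J' .$$
Let $u$ be a tuple of elements of $A$ spanning $V$.
Since $\cC$ can repeat, permute and delete coordinates, the elements $y_i\otimes u$ generate $J/J'$ as a $\cC$-module.

Now let $y=\sum_a\lambda_aa\in J(r)$, a finite sum over tuples $a\in A^r$.
Each $a$ is a homomorphism $\cC_r\to A$ and induces a map $P_a:P_{\cC_r}\to P_A$.
We have $\ev_y=\sum_a\lambda_aP_a$.
Let $\fb$ be the product of the pullbacks of $\fc^N$ along these finitely many homomorphisms.
It is an $\cS$-ideal, and $\ev_y(\fb)\subset\fc^N$.
Also $\ev_y(\fb)\subset J$, because $J$ is a submodule.
Hence $\fb$ kills the class of $y$ in $J/J'$.
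\end{proof}

\section{The stratification} \label{sec:strat}

In this section, we prove Theorems \ref{thm:layers} and \ref{thm:finite}.

\subsection{Analytic functors relative to a finite algebra} \label{sec:relative}

Let $B$ be a finite algebra.
The objects of $\cE_B$ are the pairs $(r,\alpha)$ with $\cC_r/\alpha\cong B$.
A morphism $(r,\alpha)\to(m,\gamma)$ is an $f\in\cC(r,m)$ with $f_*\alpha=\gamma$.
For a functor $M$ on $\cE_B$, a morphism $f\in\cC(r,m)$ acts on the summand $M(r,\alpha)$ of $\omega_B(M)(r)$ by $M(f)$ if $\cC_m/f_*\alpha\cong B$, and by zero otherwise.
This is functorial because the index of $f_*\alpha$ is at most that of $\alpha$, with equality exactly in the first case.

The functor $\omega_B$ is exact and commutes with direct sums.
We call an element of $\omega_B(M)$ \emph{pure} if it lies in one summand $M(r,\alpha)$.
A set of pure elements generates the submodule $\omega_B(M')$, where $M'\subset M$ is the subfunctor generated by the same set.

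By definition, $M\in\cA(B)$ if each $x\in M(r,\alpha)$ is killed in $\omega_B(M)$ by a power of $\fp_\alpha$.
By (R3), it is enough to check this on generators.
The category $\cA(B)$ is stable under subfunctors, quotients and direct sums, and $\omega_B$ maps it into $\cA_{[\leq B]}$.

\begin{Example} \label{ex:surj}
Let $M(r,\alpha)$ have as a basis the isomorphisms $\cC_r/\alpha\to B$.
Its elements are killed by $\fp_\alpha$, so $M\in\cA(B)$.
The module $\omega_B(M)$ is the quotient of $P_B$ by the span of the tuples that do not generate $B$.
\end{Example}

\begin{Lemma} \label{lem:length}
Every finitely generated $M\in\cA(B)$ has finite length.
\end{Lemma}
\begin{proof}
By (R3), there is one $e\geq1$ such that $\fp_\alpha^e$ kills $M(m,\alpha)$ for all $(m,\alpha)$.
The same holds for any subquotient $N$ of $M$.
Let $x\in N(m,\alpha)$.
Choose representatives for the $|B|$ classes of $\alpha$, and let $t_i'$ be the representative of $t_i$.
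Expand
$$\id_m=\bigotimes_{i=1}^m\big(t_i'+(t_i-t_i')\big).$$
Modulo $\fp_\alpha^e$, this is a linear combination of tuples with fewer than $|B|+e$ distinct entries.
Each such tuple factors in $\cC$ through an object smaller than $|B|+e$.
As $x=\ev_x(\id_m)$, we conclude that $\omega_B(N)$ is generated by its values at these objects.
So the length of $M$ is at most $\sum_{m<|B|+e}\dim\omega_B(M)(m)$.
This is finite because $\omega_B(M)$ is virtually polynomial.
\end{proof}

\begin{Lemma} \label{lem:ann}
Let $0\neq x\in M(r,\alpha)$.
Every ideal which kills $x$ in $\omega_B(M)$ is contained in $\fp_\alpha$.
Moreover $\dim\omega_B(M)(r+m)\geq|B|^m$ for all $m$.
\end{Lemma}
\begin{proof}
Both assertions follow if $\ev_x(\id_r\otimes u)=0$ implies $u\in\fp_\alpha$, for $u\in\kk[\cC_r^m]$.
Write $u=\sum_bu_b$, where $u_b$ is supported on the fibre over $b\in(\cC_r/\alpha)^m$.
For $d\in\cC_r^m$, the congruence $(\id_r,d)_*\alpha$ depends only on the image $b$ of $d$.
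It also determines $b$, since it restricts to $\alpha$ on $\cC_r$ and identifies $t_{r+i}$ with $d_i$.
So the elements $\ev_x(\id_r\otimes u_b)$ lie in distinct summands, and each of them vanishes.
Projecting from $r+m$ to $r$, we find that the sum of the coefficients of $u_b$ annihilates $x$.
This sum is therefore zero for every $b$, which says that $u\in\fp_\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:layers}} \label{sec:proof1}

Let $\cS'\subset\cS$ be as in the theorem.
For $M=(M_B)$ in $\prod_B\cA(B)$, put $\omega(M)=\bigoplus_B\omega_B(M_B)\in\cA_\cS$.
The hypothesis on $\cS'$ has the following consequence for congruences of $\cC_r$:
\begin{equation} \label{eq:anti}
\begin{gathered}
\text{if }\ \cC_r/\alpha\in\cS\smallsetminus\cS',\quad \cC_r/\gamma\in\cS\ \text{ and }\ \gamma\neq\alpha,\\
\text{then }\ \gamma\not\subset\alpha\ \text{ and }\ \cC_r/(\alpha\vee\gamma)\in\cS'.
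\end{gathered}
\end{equation}
Indeed, $\gamma\subsetneq\alpha$ would make $\cC_r/\alpha$ a proper quotient of a member of $\cS$.
Hence $\cC_r/(\alpha\vee\gamma)$ is a proper quotient of $\cC_r/\alpha$.

\begin{Lemma} \label{lem:torsionfree}
No nonzero submodule of $\omega(M)$ lies in $\cA_{\cS'}$.
\end{Lemma}
\begin{proof}
Let $x=\sum_\gamma x_\gamma$ be the decomposition of an element of $\omega(M)(r)$ into finitely many pure components, and choose $e$ so that $\fp_\gamma^e$ kills $x_\gamma$ for all $\gamma$.
Suppose that an $\cS'$-ideal $\fc$ kills $x$.
For each index $\alpha$, rule (R2) shows that $\fc\prod_{\gamma\neq\alpha}\fp_\gamma^e$ kills $x_\alpha$.
By \eqref{eq:anti} and \eqref{eq:prime}, this ideal is not contained in $\fp_\alpha$.
So $x_\alpha=0$ by Lemma \ref{lem:ann}.
\end{proof}

\begin{Lemma} \label{lem:sub}
Let $X\subset\omega(M)$ be a submodule, and let $M'\subset M$ be generated by the pure components of the elements of $X$.
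Then $X\subset\omega(M')$ and $\omega(M')/X\in\cA_{\cS'}$.
\end{Lemma}
\begin{proof}
Let $x=\sum_\gamma x_\gamma\in X(r)$, and choose $e\geq1$ as in the preceding proof.
Modulo $X$ we have $x_\alpha=-\sum_{\gamma\neq\alpha}x_\gamma$.
So the class of $x_\alpha$ is killed both by $\fp_\alpha^e$ and by $\prod_{\gamma\neq\alpha}\fp_\gamma^e$.
By (R1) and \eqref{eq:incl1}, it is killed by $\prod_{\gamma\neq\alpha}\fp_{\alpha\vee\gamma}^{e^2}$, which is an $\cS'$-ideal by \eqref{eq:anti}.
These classes generate $\omega(M')/X$.
\end{proof}

Taking $\cS=[\leq B]$ and $\cS'=[<B]$ gives the following.

\begin{Corollary} \label{cor:critical}
If $S\in\cA(B)$ is simple, then $\omega_B(S)$ is cyclic and all its proper quotients lie in $\cA_{[<B]}$. \qed
\end{Corollary}

\begin{Lemma} \label{lem:CRT}
Every cyclic module in $\cA_\cS$ is a quotient of a module $U$ which fits into an exact sequence
$$0\to W\to U\to\omega(M),$$
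where $M$ has finite length and $W$ lies in the Serre subcategory generated by the finitely generated objects of $\cA_{\cS'}$.
\end{Lemma}
\begin{proof}
Let the generator lie in degree $r$, and put $D=\cC_r$.
It is killed by an ideal
$$\fa=\fb\,\fp_{\alpha_1}^e\cdots\fp_{\alpha_s}^e ,$$
where $\fb$ is an $\cS'$-ideal, $e\geq1$, and the $\alpha_i$ are distinct congruences with $D/\alpha_i\in\cS\smallsetminus\cS'$.
We take $U=P_D/\gen\fa$.
If $s=0$, then $U\in\cA_{\cS'}$ and we take $M=0$.
Assume $s\geq1$, and put
$$J_i=\gen{\fp_{\alpha_i}^e},\qquad J=\bigcap_iJ_i,\qquad \fc=\fb\prod_{i<j}\fp_{\alpha_i\vee\alpha_j}^{2e}.$$
Then $\gen\fa\subset J$, and $\fc$ is an $\cS'$-ideal by \eqref{eq:anti}.
By \eqref{eq:incl2} and \eqref{eq:gen},
$$\fc J\subset\sum_i\Big(\fb\prod_{j\neq i}\fp_{\alpha_j}^e\Big)J_i\subset\gen\fa .$$
Lemma \ref{lem:F} and Proposition \ref{prop:key} now show that the kernel $J/\gen\fa$ of the map $U\to\bigoplus_iP_D/J_i$ is a finitely generated object of $\cA_{\cS'}$.

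Fix $i$, and write $\alpha=\alpha_i$, $B=D/\alpha$ and $\pi:D\to B$.
Let $Z\subset P_D$ be spanned by the tuples whose image does not generate $B$.
Then $P_D/Z=\omega_B(R)$, where $R$ is the linearization of the functor on $\cE_B$ represented by $(r,\alpha)$.
The image of $\fp_\alpha^e$ in $\omega_B(R)$ is spanned by pure elements.
Therefore
$$P_D/(Z+J_i)=\omega_B(M_i)$$
for a quotient $M_i$ of $R$ whose generator is killed by $\fp_\alpha^e$.
So $M_i\in\cA(B)$, and $M_i$ has finite length by Lemma \ref{lem:length}.

The kernel of $P_D/J_i\to\omega_B(M_i)$ is the image $Z_i$ of $Z$.
The class of a tuple $d\in Z(m)$ is killed by $\fp_{d_*\alpha}^e$, and $\cC_m/d_*\alpha$ is a proper subalgebra of $B$.
Hence $Z_i\in\cA_{\cS'}$.
Moreover $Z=\sum_CP_{\pi^{-1}(C)}$, where $C$ runs over the proper subalgebras of $B$.
The image of $P_{\pi^{-1}(C)}$ in $P_D/J_i$ is generated by any tuple of elements of $\pi^{-1}(C)$ spanning its image in the finite-dimensional space $\kk[D]/J_i(1)$.
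So $Z_i$ is finitely generated.

Put $M=\bigoplus_iM_i$.
The kernel $W$ of $U\to\omega(M)$ contains $J/\gen\fa$, and the quotient embeds in $\bigoplus_iZ_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:layers}]
In view of Proposition \ref{prop:loc} and Lemma \ref{lem:length}, only the equivalence remains.
Let $\bar\omega$ be the composite of $\omega$ with the quotient functor.
It is exact and commutes with direct sums.
By Lemma \ref{lem:torsionfree} it sends nonzero objects to nonzero objects, so it is faithful and reflects isomorphisms.

By Lemma \ref{lem:sub}, each subobject of $\bar\omega(M)$ is $\bar\omega(M')$ for some $M'\subset M$.
The essential image is therefore stable under subobjects, quotients and direct sums.
It contains the cyclic modules by Lemma \ref{lem:CRT}.
So $\bar\omega$ is essentially surjective.

By Lemma \ref{lem:torsionfree}, a morphism $\bar\omega(M)\to\bar\omega(N)$ is represented by a map $X\to\omega(N)$, where $X\subset\omega(M)$ and $\omega(M)/X\in\cA_{\cS'}$.
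By Lemma \ref{lem:sub}, its graph agrees modulo $\cA_{\cS'}$ with $\omega(L)$ for some $L\subset M\oplus N$.
The projection $L\to M$ becomes an isomorphism under $\bar\omega$, so it is an isomorphism.
The composite $M\cong L\to N$ induces the given morphism.
Thus $\bar\omega$ is full.
\end{proof}

\subsection{Proof of Theorem \ref{thm:finite}} \label{sec:proof2}

\begin{prop} \label{prop:devissage}
Let $\cS$ be a closed class.
Every finitely generated object of $\cA_\cS$ is noetherian and lies in the Serre subcategory generated by the $\omega_B(S)$, with $B\in\cS$ and $S\in\cA(B)$ simple.
Moreover $\cA_{\cH_n}\subset\cK_n$ for all $n$.
\end{prop}
\begin{proof}
A finitely generated object of $\cA_\cS$ lies in $\cA_{\cS\cap\cH_n}$ for some $n$.
We prove all assertions by induction on $n$, the case $n=-1$ being trivial.
Let $\hgt(B)=n$ and let $S\in\cA(B)$ be simple.
By Corollary \ref{cor:critical} and the induction hypothesis, every proper quotient of $\omega_B(S)$ is noetherian and lies in $\cK_{n-1}$.
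Hence $\omega_B(S)$ is noetherian, and it lies in $\cK_n$ by (K1).
Now apply Lemma \ref{lem:CRT} to the classes $\cS\cap\cH_{n-1}\subset\cS\cap\cH_n$.
\end{proof}

\begin{Lemma} \label{lem:dim}
Let $M\in\cA(B)$ have finite length.
There are polynomials $\varphi_C$, indexed by the subalgebras $C$ of $B$, such that $\dim\omega_B(M)(m)=\sum_C\varphi_C(m)|C|^m$ for all $m\geq1$.
\end{Lemma}
\begin{proof}
Choose $e$ as in the proof of Lemma \ref{lem:length}.
For a tuple $b$ of elements of $B$, let $\nu(b)\in\NN^B$ record the multiplicities of its entries.
If $b\in B^m$ generates $B$, put $M(b)=M(m,\ker b)$.
The dimension of $M(b)$ depends only on $\nu(b)$.

Fix a generating tuple $a\in B^r$, and choose terms $w_c\in\cC_r$ with $w_c(a)=c$ for $c\in B$.
For $b\in B^m$, let $\epsilon_i$ be the endomorphism of $r+m$ obtained from $\id_{r+m}$ by replacing $t_{r+i}$ with $w_{b_i}$.
The $\epsilon_i$ act on $M(a,b)$ as commuting idempotents.
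A product of $e$ operators $1-\epsilon_i$ with distinct indices lies in $\fp_{\ker(a,b)}^e$, so it acts as zero.
Hence $M(a,b)$ is the direct sum, over the subsets $I\subset\{1,\dots,m\}$ with $|I|<e$, of the images of $\prod_{i\in I}(1-\epsilon_i)\prod_{i\notin I}\epsilon_i$.
Deleting the coordinates outside $I$ identifies this image with that of $\prod_{i\in I}(1-\epsilon_i)$ on $M(a,(b_i)_{i\in I})$.
It follows that $\dim M(a,b)$ is a polynomial in $\nu(a,b)$, for all $b$.

The polynomials arising from two choices of $a$ agree on a translate of $\NN^B$, so they are equal.
Thus one polynomial $\psi$ satisfies $\dim M(b)=\psi(\nu(b))$ for all generating tuples $b$.
With $\mu$ the M\"obius function of the lattice of subalgebras, we obtain
$$\dim\omega_B(M)(m)=\frac1{|\Aut B|}\sum_{C\subset B}\mu(C,B)\sum_{b\in C^m}\psi(\nu(b)).$$
An empty $C$ contributes nothing for $m\geq1$.
For nonempty $C$, expand $\psi$ in binomial coefficients and use
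$$\sum_{b\in C^m}\prod_{c\in C}\binom{\nu(b)_c}{j_c}=\frac{m(m-1)\cdots(m-j+1)}{\prod_cj_c!}\,|C|^{m-j},\qquad j=\sum_cj_c. \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Part (1) follows from Proposition \ref{prop:devissage}.
Let $\mathcal{P}_n$ be the abelian category of finitely generated objects of $\cA_{\cH_n}$.
By Theorem \ref{thm:layers} and Lemma \ref{lem:CRT}, the quotient $\mathcal{P}_n/\mathcal{P}_{n-1}$ is equivalent to the category of finite length objects of $\prod_{\hgt(B)=n}\cA(B)$.
The exact functor $\omega$ is a section of the quotient functor.
So Quillen's localization sequence \cite[Theorem 5]{Quillen} breaks into split short exact sequences, and
\begin{equation} \label{eq:G0}
K_0(\mathcal{P}_n)=K_0(\mathcal{P}_{n-1})\oplus\bigoplus_{\hgt(B)=n,\ S}\mathds{Z}\,[\omega_B(S)].
\end{equation}
This proves the assertion on the Grothendieck group.
Part (2) follows from it and Lemma \ref{lem:dim}.
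\end{proof}

\section{Bounds for the Krull dimension} \label{sec:bounds}

In this section, we single out two kinds of congruences.
The first kind raises the Krull dimension, and the second kind can be ignored in upper bounds.

\begin{Defn}
Let $\beta$ be a congruence of a finite algebra $B$, other than equality.
\begin{enumerate}
\item $\beta$ is \emph{nil} if, for every surjection $b:\cC_r\to B$ and all $e,m$, there is $j$ such that
$\gen{\fp_{b^{-1}\beta}^{\,j}}(m)\subset\gen{\fp_{\ker b}^e}(m)$.
\item $\beta$ is \emph{idempotent} if $\gen{\fp_\beta^2}=\fp_\beta$ in $P_B$.
\end{enumerate}
\end{Defn}

\subsection{Nil congruences}

\begin{prop} \label{prop:lower}
Suppose that there is a sequence $B=B_0\to B_1\to\dots\to B_n$ in which each map is the quotient by a nil congruence.
Then, for $M\in\cA(B)$, no nonzero submodule of $\omega_B(M)$ lies in $\cK_{n-1}$.
\end{prop}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial.
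Let $B_1=B/\beta$ and $0\neq X\subset\omega_B(M)$.
We may assume that $X$ and $M$ are finitely generated.
Define
$$Y(m)=\bigoplus_{b}M(m,\ker b),$$
where $b$ runs over the generating tuples in $B^m$.
A morphism $f$ maps the summand $b$ to the summand $f(b)$ by $M(f)$ if $f(b)$ generates $B$, and to zero otherwise.
For a morphism $f:(r,\alpha)\to(m,\gamma)$ of $\cE_B$, the map $b\mapsto f(b)$ is a bijection between the generating tuples with kernel $\alpha$ and those with kernel $\gamma$.
So the diagonal maps embed $\omega_B(M)$ in $Y$.
For the same reason, $Y$ is generated by the finitely many copies $y_i$ of the generators of $M$.
Say that $y_i$ lies in the summand $b_i$.
It is killed by some $\fp_{\ker b_i}^e$, since this ideal is spanned by elements supported on single fibres.

Grouping the summands of $Y$ according to the congruence $b^{-1}\beta$, we can write $Y=\omega_{B_1}(N)$ for a functor $N$ on $\cE_{B_1}$.
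Put
$$Y_j=\sum_i\ev_{y_i}\big(\gen{\fp_{b_i^{-1}\beta}^{\,j}}\big).$$
These submodules decrease with $j$, and $\bigcap_jY_j=0$ because $\beta$ is nil.
Each $Y_j$ is generated by pure elements of $\omega_{B_1}(N)$, so $Y_j=\omega_{B_1}(N_j)$ for a subfunctor $N_j$.
By construction $N/N_j\in\cA(B_1)$.

Let $X_j=X\cap Y_j$.
If this chain were eventually constant, some $X_j$ would be zero.
Then $X$ would embed in $\omega_{B_1}(N/N_j)\in\cA_{[<B]}$, contradicting Lemma \ref{lem:torsionfree}.
So infinitely many of the quotients
$$X_j/X_{j+1}\subset\omega_{B_1}(N/N_{j+1})$$
are nonzero.
By induction, the nonzero ones lie outside $\cK_{n-2}$.
Since $X$ is noetherian, (K2) shows that $X\notin\cK_{n-1}$.
\end{proof}

\subsection{Idempotent congruences}

For a finite algebra $B$, let $\mathcal{N}_B$ be the smallest closed class containing $B/\beta$ for every minimal congruence $\beta$ which is not idempotent.

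\begin{Lemma} \label{lem:core}
If $S\in\cA(B)$ is simple, then $\omega_B(S)$ has a nonzero submodule $X_0$ whose proper quotients all lie in $\cA_{\mathcal{N}_B}$.
In particular, $X_0$ is simple if every minimal congruence of $B$ is idempotent.
\end{Lemma}
\begin{proof}
Choose $0\neq x\in S(r,\alpha)$, killed by $\fp_\alpha^e$, and identify $\cC_r/\alpha$ with $B$.
For a minimal congruence $\beta$ of $B$, let $\tilde\beta$ be its inverse image in $\cC_r$.
Let $\fj$ be the product of the $\fp_{\tilde\beta}$ over the idempotent $\beta$, and $\fn$ the product over the remaining $\beta$.

If $\beta$ is idempotent, \eqref{eq:gen} gives $\gen{\fp_\beta^N}=\fp_\beta$ for all $N\geq1$.
Equivalently, $\fp_{\tilde\beta}=\gen{\fp_{\tilde\beta}^N}+\fp_\alpha$.
By \eqref{eq:incl1} and \eqref{eq:gen}, it follows that
\begin{equation} \label{eq:stable}
\fj^e\subset\gen{\fj^N}+\fp_\alpha^e\qquad\text{for all }N\geq1 .
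\end{equation}
Put $X_0=\ev_x(\gen{\fj^e})$.
It is nonzero by \eqref{eq:prime} and Lemma \ref{lem:ann}.

Let $0\neq X\subset X_0$.
By Corollary \ref{cor:critical}, the class of $x$ modulo $X$ is killed by a product $\prod_i\fp_{\gamma_i}$ in which each $\gamma_i$ has index less than $|B|$.
By \eqref{eq:incl1}, it is killed by $(\prod_i\fp_{\alpha\vee\gamma_i})^e$.
Each $\alpha\vee\gamma_i$ strictly contains $\alpha$, so it contains some $\tilde\beta$.
Hence the class of $x$ is killed by $(\fj\fn)^N$ for some $N\geq1$.
By \eqref{eq:stable} and \eqref{eq:gen}, it is killed by $\fn^N\fj^e$.
Thus $X_0/X$ is a quotient of $\gen{\fj^e}/\gen{\fn^N\fj^e}$, which lies in $\cA_{\mathcal{N}_B}$ by Lemma \ref{lem:F} and Proposition \ref{prop:key}.
\end{proof}

\begin{prop} \label{prop:upper}
Let $\cS$ be a closed class and $v:\cS\to\{0,\dots,n\}$ a function which does not increase on passing to subquotients.
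Suppose that $v(B/\beta)<v(B)$ whenever $\beta$ is a minimal congruence which is not idempotent.
Then $\cA_\cS\subset\cK_n$.
\end{prop}
\begin{proof}
By Proposition \ref{prop:devissage}, it is enough to prove $\omega_B(S)\in\cK_{v(B)}$ for $B\in\cS$ and simple $S$.
We use induction on $|B|$.
The induction hypothesis and Proposition \ref{prop:devissage} give $\cA_{[<B]}\subset\cK_{v(B)}$ and $\cA_{\mathcal{N}_B}\subset\cK_{v(B)-1}$.
Let $X_0$ be as in Lemma \ref{lem:core}.
Then $X_0\in\cK_{v(B)}$ by (K1), and $\omega_B(S)/X_0\in\cK_{v(B)}$ by Corollary \ref{cor:critical}.
\end{proof}

The proof of the following criterion contains a relative form of the dichotomy of \cite[Theorems 1 and 2]{Kim}.

\begin{Corollary}
For a finite algebra $A$, the module $P_A$ has finite length if and only if every minimal congruence of every subquotient of $A$ is idempotent.
\end{Corollary}
\begin{proof}
For sufficiency, apply Proposition \ref{prop:upper} to $[\leq A]$ and $v=0$.
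Conversely, let $\beta$ be a minimal congruence of a subquotient $B$ which is not idempotent.
As $P_B$ is a subquotient of $P_A$, it suffices to show that the ideals $\gen{\fp_\beta^e}$ decrease strictly.

Choose a linear form $\lambda$ on $\kk[B]$ which vanishes on $\gen{\fp_\beta^2}(1)$ but not on $\fp_\beta(1)$.
Then $\lambda^{\otimes e}$ is nonzero on $\fp_\beta^e(e)$.
The space $\gen{\fp_\beta^{e+1}}(e)$ is spanned by alternating sums, over $\epsilon\in\{0,1\}^{e+1}$, of tuples $(g_1(\epsilon),\dots,g_e(\epsilon))$ with
$$g_i(\epsilon)=f_i(a_{1,\epsilon_1},\dots,a_{e+1,\epsilon_{e+1}},u).$$
Here the $f_i$ are terms, $(a_{j,0},a_{j,1})\in\beta$, and $u$ is a fixed tuple.
The mixed second differences of $\lambda\circ g_i$ vanish, so this function is affine in $\epsilon$.
A product of $e$ affine functions has zero alternating sum over $\{0,1\}^{e+1}$.
Thus $\lambda^{\otimes e}$ vanishes on $\gen{\fp_\beta^{e+1}}(e)$.
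\end{proof}

\begin{Example}
For modules of order invertible in $\kk$, the criterion holds by Lemma \ref{lem:aug}.
For join-semilattices it holds over any field: $\fp_\beta$ is generated by differences $a-b$ with $a\leq b$, and the join maps $(a-b)^{\otimes2}$ to $a-b$.
So the criterion contains the finite length theorems of \cite{Kuhn15,DG} and that of Bouc and Th\'evenaz \cite{BT} for correspondence functors.
\end{Example}

\section{The strong artinian conjecture} \label{sec:artinian}

In this section, we deduce Theorem \ref{thm:krull} from Propositions \ref{prop:devissage} and \ref{prop:lower}, and then specialize to vector spaces.

\begin{proof}[Proof of Theorem \ref{thm:krull}]
In all three cases, for a congruence $\alpha$ of a finite algebra and for fixed $m$, we have
\begin{equation} \label{eq:unip}
\gen{\fp_\alpha^j}(m)=0\qquad\text{for all large }j.
\end{equation}
In cases (a) and (b), this follows from Lemma \ref{lem:aug}, since the augmentation ideal of a finite $p$-group is nilpotent in characteristic $p$.
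In case (c), the ideal $\fp_\alpha^j$ is already stable under repeating and deleting coordinates and inserting the base point.
So it equals $\gen{\fp_\alpha^j}$, and it vanishes in degrees below $j$.

Let $M$ be a functor of finite length on $\cE_B$.
Choose $m_0$ such that each composition factor is nonzero at some $(m,\gamma)$ with $m\leq m_0$.
For $x\in M(r,\alpha)$, we have $\ev_x(\gen{\fp_\alpha^j})=\omega_B(M')$ for a subfunctor $M'\subset M$.
For large $j$, this vanishes at all $m\leq m_0$ by \eqref{eq:unip}, so $M'=0$.
Thus $M\in\cA(B)$.
Together with Lemma \ref{lem:length}, this identifies $\cA(B)$ with the locally finite functors.

Consider the length in case (a), $\log_p|B|$ in case (b), and $|B|-1$ in case (c).
This number decreases strictly on passing to a proper subquotient, and, if positive, it decreases by exactly one on passing to a suitable quotient.
So it equals $\hgt(B)$.
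By \eqref{eq:unip}, every congruence other than equality is nil.
Proposition \ref{prop:lower} therefore gives, for $M\in\cA(B)$,
\begin{equation} \label{eq:pure}
0\neq X\subset\omega_B(M)\quad\Longrightarrow\quad X\notin\cK_{\hgt(B)-1}.
\end{equation}

We know that $\cA_{\cH_n}\subset\cK_n$.
Conversely, let $F\in\cK_n$ be nonzero and finitely generated, and let $N$ be minimal with $F\in\cA_{\cH_N}$.
By Theorem \ref{thm:layers}, $F$ is isomorphic modulo $\cA_{\cH_{N-1}}$ to a nonzero $\omega(M)$.
So a subquotient of $F$ is a nonzero submodule of some $\omega_B(M_B)$ with $\hgt(B)=N$.
Then \eqref{eq:pure} forces $N\leq n$.
This proves $\cK_n=\cA_{\cH_n}$, and Theorem \ref{thm:layers} describes the layers.
Finally, $\Kdim P_A\leq\hgt(A)$ by Example \ref{ex:PA}, and equality follows from Example \ref{ex:surj} and \eqref{eq:pure}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:artinian}]
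We are in case (a) of Theorem \ref{thm:krull}.
The object $m$ of $\cC$ is $V=\Fq^m$, and the free algebra $\cC_m$ is the dual space $V^*$.
The only algebra of height $n$ is $B=\Fq^n$.
Taking orthogonals identifies the congruences $\alpha$ of $V^*$ having quotient $B$ with the $n$-dimensional subspaces $W\subset V$.
Under this identification, $f_*\alpha$ corresponds to $f(W)$.
So the functors on $\cE_B$ form the category $\mathcal{F}_{\mathrm{Gr},n}$, and $\omega_B=\omega_n$.
The equivalence and (1) now follow from Theorem \ref{thm:krull}, since $P^{\otimes n}=P_B$.
Part (2) follows from \eqref{eq:pure} and Corollary \ref{cor:critical}.

For (3), equation \eqref{eq:G0} writes $[F]$ as the sum of $[\omega_n(M)]$, with $M\neq0$ of finite length, and an integral combination of classes $[\omega_i(S)]$ with $i<n$.
Lemma \ref{lem:dim} gives the formula, and only $\omega_n(M)$ contributes to $\varphi_n$.
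The lower bound in Lemma \ref{lem:ann} shows that $\varphi_n\neq0$.
\end{proof}

\begin{remark}
By Pirashvili's Dold--Kan theorem \cite{Pira}, modules over the theory of pointed sets are equivalent to contravariant functors on finite sets and surjections.
If $|A|=n+1$, then $P_A$ corresponds to $\bigoplus_{I\subset\{1,\dots,n\}}\kk[\mathrm{Surj}(-,I)]$.
Case (c) thus shows that the projective functor $\kk[\mathrm{Surj}(-,\{1,\dots,n\})]$ has Krull dimension $n$ over every field.
\end{remark}

\section{Functors on relatively free groups} \label{sec:groups}

In this section, $\cC$ is the theory of a variety of groups and $p=\operatorname{char}\kk$.
The main point is that finite-dimensionality alone produces a congruence of finite index.

\begin{prop} \label{prop:null}
Let $F$ be a $\cC$-module with finite-dimensional values, and let $x\in F(r)$.
Then $x$ is killed by a power of $\fp_K$ for some normal subgroup $K$ of finite index in $D=\cC_r$.
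\end{prop}
\begin{proof}
Put $\fa(m)=\{u\in\kk[D^m]\mid\ev_x(\id_r\otimes u)=0\}$.
This is a submodule of $P_D$.
It is an ideal, because for $d\in D$ the element $\id_r\otimes u\otimes d$ is the image of $\id_r\otimes u$ under $(\id_{r+m},d)$.
It kills $x$, as one sees by deleting the first $r$ coordinates.
By appending constants and multiplying coordinates, we see that $\fa(m)$ is a two-sided ideal of the group algebra $\kk[D^m]$.
The algebra $\Lambda=\kk[D]/\fa(1)$ embeds linearly in $F(r+1)$, so it is finite-dimensional.

Let $\mu$ be the minimal polynomial of an element $d\in D$ in $\Lambda$.
Applying the operation $t\mapsto t^n$ to $\mu(d)\in\fa(1)$ gives $\mu(d^n)\in\fa(1)$.
The set of roots of $\mu$ in $\bar\kk$ is therefore stable under positive powers.
These roots are nonzero, so they are roots of unity of order at most $\dim\Lambda$.
Hence, on each simple $\bar\kk\otimes\Lambda$-module, the elements of $D$ have only finitely many traces.
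By Burnside's argument, $D$ acts on such a module through a finite group: its image spans the matrix algebra, and a matrix is determined by the traces of its products with a basis chosen in that image.
Let $K$ be the intersection of the kernels of these finitely many actions, and let $\Aug$ be the kernel of $\kk[D]\to\kk[D/K]$.
Then $\Aug$ maps into the radical of $\bar\kk\otimes\Lambda$, so $\Aug^e\subset\fa(1)$ for some $e\geq1$.

Suppose that $p>0$.
The image of $K$ in $\Lambda^\times$ is a finitely generated nilpotent group of finite exponent, so it is finite.
Thus the kernel $K'$ of $D\to\Lambda^\times$ has finite index, and $\fp_{K'}\subset\fa$.

Suppose that $p=0$, and let $g\in K$.
Write $g_i\in\kk[D^e]/\fa(e)$ for the class of $g$ placed in the $i$-th coordinate.
The $g_i$ commute and are unipotent; put $\xi_i=\log g_i$.
Applying the operation $t\mapsto(t^{n_1},\dots,t^{n_e})$ to $(g-1)^e\in\fa(1)$ gives $(g_1^{n_1}\cdots g_e^{n_e}-1)^e=0$.
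Equivalently,
$$(n_1\xi_1+\dots+n_e\xi_e)^e=0\qquad\text{for all integers }n_1,\dots,n_e.$$
The coefficient of $n_1\cdots n_e$ yields $\xi_1\cdots\xi_e=0$, and hence $(g_1-1)\cdots(g_e-1)=0$.
It follows that $w^{\otimes e}\in\fa$ for every element $w=gd-d$ with $g\in K$ and $d\in D$.
Choose $l\geq1$ such elements spanning $\fp_K(1)=\Aug$ modulo $\fa(1)$.
A tensor product of $le$ of them contains one of them at least $e$ times.
Therefore $\fp_K^{le}\subset\fa$.
\end{proof}

\begin{Lemma} \label{lem:minimal}
Let $N$ be a minimal normal subgroup of a finite group $B$ in the variety.
If $p>0$ and $N$ is a $p$-group, then $N$ is nil.
Otherwise $N$ is idempotent.
\end{Lemma}
\begin{proof}
In the first case, let $b:\cC_r\to B$ be surjective.
Let $\Aug$ and $\tilde\Aug$ be the kernels of the maps from $\kk[\cC_r^m]$ to $\kk[B^m]$ and to $\kk[(B/N)^m]$.
Since $N^m$ is a normal $p$-subgroup of $B^m$, some power $\tilde\Aug^j$ lies in $\Aug$.
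Then $\tilde\Aug^{je}\subset\Aug^e$, and Lemma \ref{lem:aug} shows that $N$ is nil.

In the second case, $N$ is perfect or is an elementary abelian group of order invertible in $\kk$.
So $H_1(N^m;\kk)=0$, and the augmentation ideal of $\kk[N^m]$ equals its square.
By Lemma \ref{lem:aug}, $N$ is idempotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
The equivalence in (1) follows from Proposition \ref{prop:null} and Lemma \ref{lem:F}.
By Lemma \ref{lem:minimal}, the function $v(B)=v_p(|B|)$ satisfies the hypotheses of Proposition \ref{prop:upper}.
For $p=0$, it follows that virtually polynomial modules lie in $\cK_0$.
Being noetherian, they have finite length.

For (2), Proposition \ref{prop:upper} applied to $[\leq G]$ gives $\Kdim P_G\leq v_p(|G|)$.
If $p>0$, let $Q$ be a Sylow $p$-subgroup of $G$.
Dividing successively by central subgroups of order $p$ gives a sequence of $v_p(|G|)$ quotients of $Q$ by nil congruences.
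Proposition \ref{prop:lower} and Example \ref{ex:surj} give $\Kdim P_Q\geq v_p(|G|)$, and $P_Q\subset P_G$.

For (3), let $L$ be a simple module with finite-dimensional values.
By (1), there is a least $n$ with $L\in\cA_{\cH_n}$.
By Theorem \ref{thm:layers}, there is a unique pair $(B,S)$, with $\hgt(B)=n$ and $S$ simple, such that $L\cong\omega_B(S)$ modulo $\cA_{\cH_{n-1}}$.
Since $L$ is simple, Lemma \ref{lem:torsionfree} shows that this isomorphism comes from an embedding $L\subset\omega_B(S)$.
Conversely, if $L$ embeds in some $\omega_{B'}(S')$ with $S'$ simple, then Lemmas \ref{lem:torsionfree} and \ref{lem:sub} give $\hgt(B')=n$ and $(B',S')\cong(B,S)$.

By Corollary \ref{cor:critical} and Lemma \ref{lem:torsionfree}, any two nonzero submodules of $\omega_B(S)$ intersect nontrivially.
So its socle is simple or zero.
If $O_p(B)=1$, the socle is nonzero by Lemmas \ref{lem:minimal} and \ref{lem:core}.
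If $O_p(B)\neq1$, then $B$ has a nil congruence, and the socle is zero by Proposition \ref{prop:lower}.
\end{proof}

\end{document}
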